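# Box dimension of limit sets of finitely generated Kleinian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a finitely generated Kleinian group acting on the 2-sphere, the box dimension of the limit set exists and equals the Hausdorff dimension. We prove that both statements fail in all sufficiently high dimensions, even for free groups.

More generally, there is an absolute constant $s$ such that every non-empty compact set $E\subset\mathbb R^k$ is a plane section of the limit set $\Lambda\subset\mathbb R^{k+2s}$ of a finitely generated Kleinian group with critical exponent at most $s$, and
$$\dim_{\mathrm H}\Lambda=\dim_{\mathrm H}E+s,\qquad N_r(\Lambda)\approx r^{-s}N_r(E).$$
Here $N_r$ is the covering number at scale $r$. For fixed $k$, all these groups occur, up to conjugacy, in a single real-analytic circle of representations.

## 1. Introduction

### 1.1. Conformal invariance and box dimension

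A set which is invariant under conformal dynamics contains almost undistorted copies of itself at many scales, so one expects its covering numbers to obey a power law. Write $N_r(E)$ for the least number of balls of radius $r$ needed to cover $E$. The *lower* and *upper box dimensions* $\underline{\dim}_{\mathrm B}E$ and $\overline{\dim}_{\mathrm B}E$ are the lower and upper limits of $\log N_r(E)/\log(1/r)$ as $r\to0$. The box dimension *exists* if they agree.

For attractors of finitely many conformal contractions, the box dimension exists and equals the Hausdorff dimension [9]. Without conformality it need not exist. This was shown by Jurga for invariant sets of toral endomorphisms [15], by Baker, Banaji, Feng, Lai & Xiong for bi-Lipschitz attractors [2], and very recently by Banaji for self-affine sets [3]. Banaji & Rutar [4] asked for which invariant sets of expanding systems the box dimension exists, and found conformal examples where it does not. Their sets are non-compact and are generated by infinitely many maps.

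We study compact sets generated by finitely many conformal maps, without assuming uniform expansion. Let $\operatorname{M\ddot ob}(d)$ be the group of Möbius transformations of $\mathbb R^d\cup\{\infty\}$, which is also the isometry group of hyperbolic space $\mathbb H^{d+1}$. A *Kleinian group* is a discrete subgroup $\Gamma<\operatorname{M\ddot ob}(d)$. Its *limit set* $\Lambda$ is the accumulation set of an orbit $\Gamma x\subset\mathbb H^{d+1}$. Its *critical exponent* $\delta$ is the exponent of convergence of $\sum_{\gamma\in\Gamma}e^{-t\,d_{\mathbb H}(x,\gamma x)}$.

**Question 1.1.** Does the box dimension of the limit set of a finitely generated Kleinian group exist? Does it equal the Hausdorff dimension?

For non-elementary geometrically finite groups, both dimensions equal $\delta$, by work of Sullivan [21] and Stratmann & Urbański [20]. For $d=2$, Bishop and Bishop & Jones [5, 6] answered both questions positively for all finitely generated groups. They also showed that, for non-elementary groups, the common value is $\delta$ when $\Lambda$ has zero area. For infinitely generated groups the dimensions can differ; see for instance [11, §2.3]. Falk & Matsuzaki [10] identified $\overline{\dim}_{\mathrm B}\Lambda$ with the growth rate of the convex hull of $\Lambda$, and pointed out that the existence of this rate as a limit comes down to the existence of the box dimension.

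Several finiteness theorems are known to fail when $d\geq3$; see Kapovich's survey [17]. As far as we know, Question 1.1 has remained open there. We answer both parts negatively.

**Theorem A.** *There is an absolute constant $s\in\mathbb N$ with the following property. Whenever $d>2s$ and $s\leq t_1\leq t_2\leq t_3\leq d-s$, there is a Kleinian group $\Gamma<\operatorname{M\ddot ob}(d)$, free of finite rank, such that*
$$\delta\leq s,\qquad \dim_{\mathrm H}\Lambda=t_1,\qquad \underline{\dim}_{\mathrm B}\Lambda=t_2,\qquad \overline{\dim}_{\mathrm B}\Lambda=t_3.$$

In particular, the four quantities can all be distinct, with arbitrarily large gaps.

### 1.2. Prescribing the limit set

Theorem A holds because these limit sets can imitate any compact set at all scales. From now on $s$ denotes the same absolute constant, and $\mathbb R^k\subset\mathbb R^d$ is the span of the first $k$ coordinate vectors.

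**Theorem B.** *Let $E\subset\mathbb R^k$ be non-empty and compact, and let $d\geq k+2s$. There is a Kleinian group $\Gamma<\operatorname{M\ddot ob}(d)$, free of finite rank, with $\delta\leq s$ and $\Lambda\subset\mathbb R^d$, such that*
$$\Lambda\cap\mathbb R^k=E,\qquad \dim_{\mathrm H}\Lambda=\dim_{\mathrm H}E+s,\qquad N_r(\Lambda)\approx r^{-s}N_r(E)\quad(0<r\leq1).$$

This follows from our main result. A *continuum* is a non-empty compact connected set.

**Theorem C.** *Let $k\in\mathbb N$ and $d\geq k+s$. There are a free group $H$ of finite rank and a real-analytic family of representations $\rho_\theta\colon H\to\operatorname{M\ddot ob}(d)$, $\theta\in\mathbb R/\mathbb Z$, with the following property. For every continuum $K\subset[0,1]^k$ there is a $\theta$ such that $\rho_\theta$ is discrete and faithful and, after conjugation by a similarity,*

1. *$\Lambda\subset\mathbb R^d$ and $\Lambda\cap\mathbb R^k=K$;*
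2. *$\delta\leq s$ and $\dim_{\mathrm H}\Lambda\leq\max\{s,\dim_{\mathrm H}K\}$;*
3. *$N_r(\Lambda)\lesssim\sup_{r\leq r'\leq1}(r'/r)^sN_{r'}(K)$ for $0<r\leq 1$.*

Two comments are in order. First, the bound in (3) has the same form as the asymptotic formula of Banaji & Rutar [4, Theorem C], with $K$ in the role of their set of fixed points. Second, it is essential that $s$ does not depend on $k$, since this is what allows $K$ to dominate the rest of the limit set.

### 1.3. The construction and its antecedents

We start with a finite cluster of balls and reflect it repeatedly in two almost parallel mirrors. This produces a necklace. Small changes to the mirrors make the necklace turn or shrink, so it can be steered to accumulate on $K$.

The difficulty is to obtain a *finitely generated* group whose limit set meets every cluster of an aperiodic necklace. We build an infinite 2-complex which records the run of a counter machine, and whose relations express every loop in terms of earlier loops. The machine decides when to turn and shrink. The direction of each turn is read from the Liouville-type parameter $\theta$.

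Several ingredients have a history. Encoding computation in finitely generated subgroups goes back to Higman [13]. Our relations are modelled on the construction of Rips [19] and its negatively curved version by Wise [22]. Even-sided polygonal complexes were realised in real hyperbolic space by Kapovich [16] and, using reflection groups, by Desgroseilliers & Haglund [8]; Lemma 2.3 follows their approach. Varying the mirrors is a form of bending [14]. A Liouville parameter also appears, in a different way, in [3].

### 1.4. Further research

The constant $s$ comes from a separability theorem, and we have not estimated it. In particular, we do not answer Question 1.1 for small $d\geq3$. It would also be interesting to determine all possible quadruples $(\delta,\dim_{\mathrm H}\Lambda,\underline{\dim}_{\mathrm B}\Lambda,\overline{\dim}_{\mathrm B}\Lambda)$.

### 1.5. Notation, conventions, and structure

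We write $f\lesssim g$ or $f=O(g)$ if $|f|\leq Cg$ for a constant $C$, and $f\approx g$ if $f\lesssim g\lesssim f$. Implicit constants may depend on $k$, $d$ and the given compact set. A constant is *absolute* if it depends on none of these, nor on $\theta$. The ball $B(x,r)$ is open and Euclidean.

We use two known results.

**(T1)** A locally isometric embedding of a complete connected length space into a complete CAT(0) space is an isometric embedding [7, Proposition II.4.14].

**(T2)** If a hyperbolic group acts properly and cocompactly on a CAT(0) cube complex, then each of its quasiconvex subgroups is an intersection of finite-index subgroups. This is due to Agol [1] and Haglund & Wise [12].

In §2 we construct the 2-complex. In §3 we define $\rho_\theta$, give a criterion for discreteness, and choose $\theta$. Theorem C is proved in §4, and Theorems B and A in §5.

## 2. A coloured complex with prescribed labels

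### 2.1. Statement of the combinatorial result

A *programme* is a computable sequence of integers $(\nu_j)_{j\geq0}$ with $\nu_0=0$ and $|\nu_{j+1}-\nu_j|\leq2$.

We colour edges using two finite sets $\mathcal A,\mathcal B$ and two further colours $a,b$. Colours in $\mathcal C=\mathcal A\sqcup\mathcal B$, and edges with these colours, are *ordinary*. A pair of colours is *linked* if it belongs to $\mathcal A\times\mathcal B$, $\mathcal A\times\{a\}$ or $\mathcal B\times\{b\}$. A *$\{c,c'\}$-component* is a component of the graph formed by all vertices and the edges of colours $c,c'$. A *strand* is an $\{a,b\}$-component.

**Proposition 2.1.** *There are an integer $p\geq20$ and finite sets $\mathcal A,\mathcal B$ such that the following holds for every $M\geq4$ and every programme. There are a simply connected edge-coloured 2-complex $Y$, a colour-preserving action on $Y$ of a free group $H$ of finite rank, and integer functions $\alpha,\beta$ on the vertices, such that:*

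1. *No edge is a loop, and no two edges at a vertex have the same colour. Every endpoint of an ordinary edge meets an $a$-edge and a $b$-edge.*
2. *Each face is bounded by a $2p$-cycle whose edges alternate between two linked colours. If $c,c'$ are linked, each $\{c,c'\}$-component either bounds exactly one face or is a path with at most $p$ vertices. If $c,c'$ both lie in $\mathcal A$ or both lie in $\mathcal B$, it is a path with at most $3$ vertices.*
3. *The function $\alpha$ is constant along edges with colours in $\mathcal A\cup\{a\}$, and $\beta$ is constant along edges with colours in $\mathcal B\cup\{b\}$. Each element of $H$ changes $\alpha$ and $\beta$ by constants in $M\mathbb Z$.*
4. *The group $H$ permutes the strands freely. Each strand is a path with at most $5$ vertices or a ray. There is a ray $Z_0=y_0y_1y_2\cdots$ in which $y_{2j}y_{2j+1}$ is an $a$-edge with $\alpha=\nu_j$, and $y_{2j+1}y_{2j+2}$ is a $b$-edge with $\beta=\nu_j$. Every other ray has the same form, up to adding constants in $M\mathbb Z$ to $\alpha$ and $\beta$.*
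5. *For each $i\geq1$ there is $\gamma\in H\setminus\{1\}$ such that $y_i$ is joined to $\gamma y_i$ by a path of ordinary edges, whose length is bounded independently of $i$.*

### 2.2. Encoding a counter machine

Let $V=(\mathbb Z/M)^3\times\mathbb N_0^{n-3}$. The coordinates $q_4,\dots,q_n$ of $q\in V$ are *counters*, and $I(q)=\{i\geq4:q_i>0\}$. A *counter machine* has finitely many states and a position in $V$. The current state and the set $I(q)$ determine the next state and a move by $0$ or $\pm e_i$, which never decreases a zero counter.

Counter machines can evaluate a universal computable function [18]. We can therefore fix $n$ and one machine, independent of $M$ and the programme, which behaves as follows when started at $Ne_5$, where $N$ is a code for the programme. For $j=0,1,\dots$ in turn, it:

- starts with $q_4=2j$, computes $\Delta=\nu_{j+1}-\nu_j$, stores $\Delta$ in its state, and restores its position;
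- enters an *output state* $(b,\Delta)$, and then moves by $v_{(b,\Delta)}=\Delta e_1+e_4$;
- enters an output state $(a,\Delta)$, and then moves by $v_{(a,\Delta)}=\Delta e_2+e_4$.

It is in an output state at no other time. Since the machine is deterministic and $q_4$ is unbounded, it never visits a position twice in the same state.

Call $l\geq4$ *open* for $I\subset\{4,\dots,n\}$ if $l\geq i$ for all $i\in I$. The steps $q\to q+e_l$, with $l$ open for $I(q)$, form a spanning forest of $V$. Its set of roots is the finite set $V_0=\{q:I(q)=\varnothing\}$.

We define a directed graph $Y_0$ on $V$, with edges labelled by finitely many *letters*. Each letter has a *class* in $\{A,B,a,b\}$ and a *displacement* $v\in\mathbb Z^n$. It labels one edge from $q$ to $q+v$ for each $q$ specified below.

| Letter | Class | Displacement | Initial points $q$ |
|---|---|---|---|
| $u^C$ | $C$ | $0$ | all |
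| $f_I^C$ | $C$ | $0$ | $I(q)=I$ |
| $\omega^C$ | $C$ | $0$ | the machine visits $q$ in state $\omega$ |
| $x_i$ | $B$ if $i=1$, otherwise $A$ | $e_i$ | all |
| $\tau_{I,l}$ | $B$ | $e_l$ | $I(q)=I$ |
| $w_v^C$ | $C$ | $v$ | all |
| $\lambda_a$; $\lambda_b$ | $a$; $b$ | $e_3$; $-e_3$ | $q_3=0$ |
| $t_\omega$, for $\omega=(c,\Delta)$ | $c$ | $v_\omega$ | the machine visits $q-2e_3$ in state $\omega$ |

Here $C\in\{A,B\}$, $\omega$ is a state, and $l$ is open for $I$. For $w_v^C$ we take all $v\in\{-3,\dots,3\}^3\times\{0,1\}^{n-3}$ with $v_1=0$ if $C=A$, and $v_2=0$ if $C=B$. Thus
$$v_1=0\text{ for all letters of class }A\text{ or }a,\qquad v_2=0\text{ for all letters of class }B\text{ or }b.\tag{2.1}$$
A word can be *read from* $q$ if it labels a path starting at $q$. Such a path is unique.

Next we list finitely many *rules*. Each consists of two words of total displacement zero, a *trigger* and a *body*. One letter of the body is underlined.

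| | Trigger | Body | Range |
|---|---|---|---|
| R1 | $f_I^Af_I^B$ | $\underline{x_l}\,\tau_{I,l}^{-1}$ | $l$ open for $I$ |
| R2 | $f_I^Af_I^B$ | $x_l\,\underline{z}\,x_l^{-1}$ | $l$ open for $I$; $z=u^C$ or $f^C_{I\cup\{l\}}$ |
| R3 | $f_I^Af_I^B$ | $x_l\,\underline{x_i}\,x_l^{-1}x_i^{-1}$ | $l$ open for $I$; $i<l$ |
| R4 | $u^Au^B$ | $\underline{w_v^C}\,(x_1^{v_1}\cdots x_n^{v_n})^{-1}$ | all $w_v^C$ |
| R5 | $\omega^Af_I^B$ | $x\,\underline{\omega'^C}\,x^{-1}$ | all $\omega,I,C$ |
| R6 | $f_I^C\lambda_cu^C\lambda_c^{-1}$ | $w^C_{e_l}\,\underline{\lambda_c}\,(w^C_{e_l})^{-1}\lambda_c^{-1}$ | $l$ open for $I$ |
| R7 | $\omega^C\lambda_cu^C\lambda_c^{-1}$ | $w^C_{2e_3}\,\underline{t_\omega}\,(w^C_v)^{-1}\lambda_c^{-1}$ | $\omega=(c,\Delta)$ |

In R5, $\omega'$ is the state which follows $(\omega,I)$, and $x$ is the corresponding move, so $x$ is $x_i^{\pm1}$ or empty. In R6 and R7, $(c,C)$ is $(a,A)$ or $(b,B)$. In R7, $v$ is chosen to make the total displacement zero. Finally, we insert letters $u^A,u^B$ in the bodies of R1–R5, only where needed, so that their classes read $ABAB\cdots AB$.

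An *application* of a rule is a point $q$ from which its trigger can be read. The *initial edges* are the $\tau$-edges, the edges labelled $u^C,f_\varnothing^C,x_1,x_2,x_3,\lambda_a,\lambda_b$ which start in $V_0$, and the two loops recording the starting configuration of the machine.

**Lemma 2.2.** *In every application, the body can also be read from $q$. Each non-initial edge is underlined in exactly one application, and no initial edge is underlined. The applications can be well-ordered so that every non-underlined letter in a trigger or body traverses an edge which is initial or was underlined earlier.*

*Proof.* The first claim is immediate from the tables.

A point $q'\notin V_0$ has a unique parent $q=q'-e_l$ in the forest, where $l=\max I(q')$. Its loops $u^C$ and $f^C_{I(q')}$ are underlined by R2 at $q$. Its edges $x_i$ with $i<l$ are underlined by R3 at $q$, and its $\lambda$-edges, if any, by R6 at $q$. The remaining non-initial $x$-edges are parallel to the forest and are underlined by R1. The $w$-edges and $t$-edges are underlined by R4 and R7. Each configuration after the first has exactly one predecessor in the run, so its loops are underlined exactly once, by R5.

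For the ordering, first take R1 and R2 by increasing $q_4+\dots+q_n$. At each $q$, begin with R1 and then the case $z=u^B$ of R2. Then take R3, R4, R5, R6 and R7 in turn, ordering R3 and R6 by $q_4+\dots+q_n$ and R5 by time. Both $x_l$-edges in R3 are parallel to the forest, so this order has the required property. ∎

Fix an even $p\geq20$ which exceeds the length of every body by at least $18$. The *template* of a rule is its body followed by the power of its trigger which makes the total length $2p$.

We now remove repetitions from the templates. Call a letter *multiple* if it has class $A$ or $B$ and is not a $\tau$-letter. Number all occurrences of multiple letters in all templates by distinct integers $\iota\geq1$. Choose $N_0$ so large that the numbers $2^\iota-2^{\iota'}$, for $\iota\neq\iota'$, are non-zero and distinct modulo $N_0$. Replace each multiple letter, and each edge of $Y_0$ which it labels, by $N_0$ copies indexed by $\mathbb Z/N_0$.

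A template from R1–R5 gives one *relator* for each $i\in\mathbb Z/N_0$, obtained by using the copy $i+2^\iota$ at occurrence $\iota$. A template from R6 or R7 gives only the relator with $i=0$. Let $X$ be the finite one-vertex 2-complex with these letters and relators. It does not depend on $M$ or the programme.

The link of the vertex of $X$ is bipartite, with classes $A,b$ on one side and $B,a$ on the other. It has no repeated edges, for the following reasons.

- At a corner between two multiple letters, the difference of the indices determines the two occurrences. The indices themselves then determine the relator.
- Each $\tau$-letter occurs only once in the templates, so the corners at either of its ends involve distinct indices.
- A copy of a multiple letter occurs at most once in all the relators from R6 and R7 together.

Hence the link has no cycle of length less than $4$.

Let $Y_1$ be the graph $Y_0$, with its edges multiplied as above, and with one face for each application of a rule and each relator of that rule. The labelling gives a map $Y_1\to X$ which is locally injective on the 1-skeleton.

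By Lemma 2.2, $Y_1$ is built from the graph of initial edges by repeatedly adding a new edge together with a face which traverses it exactly once. This does not change the fundamental group. The graph of initial edges is connected, and is a forest plus finitely many edges. Therefore
$$\pi_1(Y_1)\text{ is free of finite rank.}\tag{2.2}$$
Moreover, any $p-2$ cyclically consecutive letters of a template contain a whole trigger. By Lemma 2.2 and uniqueness of reading,
$$\text{a path of at least }p-2\text{ edges in }Y_1\text{ runs along a face if its image in }X\text{ does.}\tag{2.3}$$

### 2.3. Colouring the edges

Make each face of $X$ a regular right-angled hyperbolic $2p$-gon. The link has no cycle of length less than $2\pi$, so the universal cover $\widetilde X$ is CAT($-1$), and $G=\pi_1(X)$ is hyperbolic. Subdividing each face into $2p$ squares gives a CAT(0) square complex. Thus (T2) applies to $G$.

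**Lemma 2.3.** *There is a finite colouring of the edges of $\widetilde X$, invariant under a finite-index normal subgroup $G'<G$, with the following properties. Adjacent edges have different colours, and the boundary of each face alternates between two colours. A non-backtracking path of three edges whose first and last colours agree runs along a face.*

*Proof.* Consider the equivalence relation on edges generated by being two apart on the boundary of a face. Let $W$ be an equivalence class.

Build a tree of polygons $\mathcal N$ as follows. Start with an edge of $W$, and mark it. Attach a copy of every face containing it, and mark alternate edges of these faces. Along each newly marked edge, attach copies of all the other faces containing its image in $\widetilde X$, and continue.

Every vertex of $\mathcal N$ lies on exactly one marked edge. Its link is a star of diameter at most $\pi$, which maps injectively into the link in $\widetilde X$. The latter has no cycle shorter than $2\pi$, so the star is isometrically embedded. Hence $\mathcal N\to\widetilde X$ is a locally isometric embedding. By (T1), $\mathcal N$ is a convex subcomplex of $\widetilde X$, and its marked edges are exactly those of $W$.

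It follows that no two edges of $W$ are adjacent. If an edge joins two edges of $W$, then by convexity it is an unmarked edge of $\mathcal N$, so the three edges run along a face.

The stabiliser $G_W$ of $W$ has finitely many orbits on $W$. It therefore acts cocompactly on $\mathcal N$ and is quasiconvex. The translates $gW\neq W$ which come within one edge of $W$ fall into finitely many $G_W$-orbits, represented by $g_1W,\dots,g_rW$. By (T2), some finite-index subgroup contains $G_W$ but none of the $g_i$. No element of this subgroup takes $W$ to such a translate.

Choose such a subgroup for one $W$ in each of the finitely many $G$-orbits. Let $G'$ be a finite-index normal subgroup contained in all of them. Colour each edge by the $G'$-orbit of its equivalence class. Two edges of the same colour which are at most one edge apart then lie in the same equivalence class, and the lemma follows. ∎

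*Proof of Proposition 2.1.* Edges two apart on a face have the same class in $\{A,B,a,b\}$, so we may refine the colouring to record this class. Let $\mathcal A$ and $\mathcal B$ be the sets of colours of classes $A$ and $B$.

Lift $Y_1\to X$ to a map $\widetilde Y_1\to\widetilde X$. Pull back the colours of edges of classes $A$ and $B$, and colour the other edges $a$ or $b$ according to their class. At each vertex of $\widetilde Y_1$ without an $a$-edge, attach an $a$-edge ending at a new leaf, and do the same for $b$. This is $Y$. Let $H$ be the preimage of $G'$ in $\pi_1(Y_1)$. By (2.2), it is free of finite rank.

In $Y_1$, the $\lambda$-edges form disjoint paths with two edges, in the layers $q_3\in\{-1,0,1\}$. The $t$-edges form one ray in the layer $q_3=2$, with classes $b,a,b,\dots$. Together with Lemma 2.3, this gives (1). These components are trees, so $H$ permutes the strands freely.

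Displacements sum to zero around each face. Summing their first and second coordinates along paths from the start of one lifted ray therefore defines functions $\alpha$ and $\beta$ on $\widetilde Y_1$. Give each new leaf the values of its neighbour. Then (3) follows from (2.1), and (4) from the behaviour of the machine. The vertex $y_0$ is a new leaf.

For (2), Lemma 2.3 shows that faces alternate between linked colours. If $c,c'$ both lie in $\mathcal A$ or both in $\mathcal B$, no face contains both, so there is no alternating path of three edges.

Now let $c,c'$ be linked, and suppose that a component is not a path with at most $p$ vertices. It then contains a non-backtracking walk with $p$ edges. Delete any non-ordinary edge at either end. In the image of the remaining walk in $\widetilde X$, every three consecutive edges which begin and end with an ordinary edge run along a face. These faces all coincide. For two ordinary colours, this is because a corner determines its face. Otherwise, it is because an ordinary edge lies on at most one face coming from R6 or R7. By (2.3), the walk runs along a face of $Y$. By (1), the boundary of this face is the whole component. The face is unique because the link of $X$ has no repeated edges.

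Finally, a loop labelled by a copy of $u^A$ is a closed local geodesic in $X$, since its two ends lie on the same side of the bipartite link. Its $[G:G']$-th power is therefore a non-trivial element of $G'$. Such a loop is present at every vertex of $Y_1$, which gives (5). ∎

From now on $p$, $\mathcal A$ and $\mathcal B$ are fixed. They are absolute.

## 3. A circle of representations

### 3.1. Balls and mirrors

Let $m\in\{k+1,k+2\}$ be odd. We work in $\mathbb R^d=\mathbb R^m\oplus\mathbb R^{\mathcal C}$, with orthonormal basis $e_1,\dots,e_m$ and $e_c$, $c\in\mathcal C$. Let $\mathbb H=\mathbb R^d\times(0,\infty)$ be the upper half-space, with base point $o=(0,1)$. Balls and reflections are extended to $\mathbb R^{d+1}$. Set
$$\zeta=\sqrt{\tfrac12\left(\cos\tfrac\pi p-\cos\tfrac\pi4\right)},\qquad \zeta'=\sqrt{1+\cos\tfrac\pi4},\qquad L=\zeta+\cos\tfrac\pi p.$$
Then $0.37<\zeta<0.39$, $1.3<\zeta'<1.31$ and $1.35<L<1.39$.

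Let $D_c$ be the open unit ball centred at $\zeta e_1+\zeta'e_c$ if $c\in\mathcal A$, and at $-\zeta e_1+\zeta'e_c$ if $c\in\mathcal B$. Let $R_c$ be the reflection in $\partial D_c$, and let $D^+$ be the union of the concentric balls of radius $2$.

Two unit spheres with centres at distance $2\cos(\phi/2)$ meet at angle $\phi$, measured outside both balls. So $\partial D_c$ and $\partial D_{c'}$ meet at angle $\pi/p$ if $c,c'$ are linked, and at angle $\pi/4$ otherwise.

Let $\kappa$ be a large integer. For $0\leq i\leq m$ we define a pair of mirrors $a^{(i)},b^{(i)}$. The first meets $\partial D_c$ at angle $\pi/p$ for every $c\in\mathcal A$, and the second does so for every $c\in\mathcal B$. Write $T^{(i)}=R_{a^{(i)}}R_{b^{(i)}}$ for the product of the two reflections.

- **Type $0$ (going straight).** The mirrors are the hyperplanes $x_1=L$ and $x_1=-L$. Then $T^{(0)}$ is translation by $4Le_1$.
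- **Type $1$ (shrinking).** The mirrors are spheres centred at $te_1$, for large $t$. The angle conditions give radii $t-L+o(1)$ and $t+L+o(1)$. Then $T^{(1)}$ is a homothety, whose ratio is less than $1$ and tends to $1$ as $t\to\infty$. Choose $t$ so that the ratio is $2^{-1/\kappa}$.
- **Type $i\geq2$ (turning).** Take $b^{(i)}=b^{(0)}$ and
$$a^{(i)}=\left\{x:\left\langle x-\zeta e_1,\ \cos\tfrac{\pi}{4\kappa}\,e_1+\sin\tfrac{\pi}{4\kappa}\,e_i\right\rangle=\cos\tfrac\pi p\right\}.$$
Then $T^{(i)}$ is a rotation, whose linear part turns $e_1$ towards $e_i$ through the angle $\pi/(2\kappa)$.

Identify $\operatorname{span}(e_2,\dots,e_m)$ with $\mathbb C^{(m-1)/2}$. Let $U=U_\theta$ act on this subspace by $e^{2\pi\mathrm i\theta}$, and trivially on its orthogonal complement. Then $U$ fixes $o$ and preserves every $D_c$, every $b^{(i)}$, and the mirrors $a^{(0)}$ and $a^{(1)}$.

Put $M=2m$. An integer $\nu$ has *type* $0$ if it is even, and type $i\in\{1,\dots,m\}$ if $\nu\equiv2i-1\pmod M$. For $\nu$ of type $i$, set
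$$a_\nu=U^\nu a^{(i)},\qquad b_\nu=b^{(i)},\qquad T_\nu=R_{a_\nu}R_{b_\nu}=U^\nu T^{(i)}U^{-\nu}.$$

**Lemma 3.1.** *There are absolute constants $\kappa\geq40$ and $0<\eta_0<1/4$ such that the following hold for all $a=a_\nu$ and $b=b_{\nu'}$.*

1. *$|T_\nu(0)-4Le_1|\leq1$, $\ d_{\mathbb H}(o,R_ao)\leq3$, and $D^+\cup R_aD^+\subset B(0,10)$.*
2. *A ball of radius $\eta_0$ meets at most two of the balls $D_c,R_aD_c,R_bD_c$ $(c\in\mathcal C)$. If it meets one of them, it contains none of $o,R_ao,R_bo$. If it meets $D_c$ and another, the other is some $D_{c'}$, or is $R_aD_c$ with $c\in\mathcal A$, or is $R_bD_c$ with $c\in\mathcal B$.*
3. *If $g$ is a product of between $2$ and $100$ reflections, alternately in mirrors $a_\nu$ and $b_\nu$ with arbitrary indices, then $gD^+\cap D^+=\varnothing$.*

*Proof.* First suppose that all mirrors have type $0$. Then (1) is a direct calculation. In (3), the centres of the balls in $D^+$ and $gD^+$ have first coordinates differing by at least $4L-2\zeta>4$.

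For (2), the centres of the $D_c$ are at mutual distance at least $2\cos(\pi/8)>\sqrt3$. So no three of their closures have a common point. The centres of $D_c$ and $R_aD_{c'}$ are more than $2$ apart unless $c=c'\in\mathcal A$, and similarly for $b$. The centres of $R_aD_c$ and $R_bD_{c'}$ are more than $4$ apart. The points $o,R_ao,R_bo$ are more than $1.6$ from all centres. Compactness now gives (2), with $2\eta_0$ in place of $\eta_0$. All centres lie in $\mathbb Re_1\oplus\mathbb R^{\mathcal C}$, and projecting to this subspace shows that $\eta_0$ does not depend on $m$.

As $\kappa\to\infty$, the reflections in $a_\nu$ and $b_\nu$ converge to those of type $0$. The convergence is uniform on bounded sets and uniform in $m,\theta,\nu$. All the conditions above hold with room to spare, so they persist for large $\kappa$. ∎

### 3.2. A criterion for discreteness

Fix a programme, and take $Y$ and $H$ from Proposition 2.1. Assign a reflection $R_e$ to each edge $e$. It is $R_c$ for an ordinary edge of colour $c$, the reflection in $a_{\alpha}$ for an $a$-edge, and the reflection in $b_\beta$ for a $b$-edge.

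By Proposition 2.1(2) and (3), the edges of each face alternate between two fixed mirrors meeting at angle $\pi/p$. So the product of the reflections around the face is the identity. Since $Y$ is simply connected, a choice of similarity $g_{y_0}$ determines Möbius maps $g_y$ with
$$g_{y'}=g_yR_e\qquad\text{for every edge }e=yy'.$$
If $\gamma\in H$ changes $\alpha$ by $\chi(\gamma)\in M\mathbb Z$, then $R_{\gamma e}=U^{\chi(\gamma)}R_eU^{-\chi(\gamma)}$ for every $e$. Hence
$$\rho_\theta(\gamma)=g_{\gamma y}\,U^{\chi(\gamma)}g_y^{-1}\tag{3.1}$$
does not depend on $y$, and defines a representation of $H$. For fixed $g_{y_0}$ it is real-analytic in $\theta$. Changing $g_{y_0}$ conjugates it by a similarity.

Define the *centre* of a vertex $y$ and the *piece* of a strand $Z$ by
$$x_y=g_yo,\qquad P_Z=\mathbb H\setminus\bigcup_{y\in Z}\bigcup_{c\in\mathcal C}g_yD_c.$$
Each piece is closed and hyperbolically convex. By (3.1), $\rho_\theta(\gamma)$ takes $x_y$ to $x_{\gamma y}$ and $P_Z$ to $P_{\gamma Z}$. By Proposition 2.1(4), the balls and centres of any ray are the image of those of $Z_0$ under one Möbius map.

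For the rest of §3.2 we assume that
$$g_yD^+\cap g_{y'}D^+=\varnothing\quad\text{for all distinct non-adjacent }y,y'\in Z_0,\tag{3.2}$$
where adjacency is taken within the strand. The same then holds in every ray, and it holds in finite strands by Lemma 3.1(3). So within $g_yD^+$, only the balls of $y$ and its neighbours in $Z$ affect $P_Z$. Since $o\in D^+$, each centre lies in the interior of its piece.

Let $e=yy'$ be an edge of colour $c\in\mathcal A$, with $y\in Z$ and $y'\in Z'$. By Lemma 3.1(2),
$$P_Z\cap g_y\partial D_c=g_y\Bigl((\mathbb H\cap\partial D_c)\setminus\Bigl(R_{a_{\alpha(y)}}D_c\cup\bigcup_{c'\neq c}D_{c'}\Bigr)\Bigr).$$
Since $\alpha(y)=\alpha(y')$ and $R_c$ fixes $\partial D_c$ pointwise, this set equals $P_{Z'}\cap g_{y'}\partial D_c$. We call it the *wall* of $e$. The two pieces lie on opposite sides of it. The same holds for $c\in\mathcal B$.

Let $\mathcal M$ be the disjoint union of all pieces, glued along all walls, with its length metric. It is connected, and there is a natural map $\operatorname{dev}\colon\mathcal M\to\mathbb H$.

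**Lemma 3.2.** *There is an absolute $0<\eta<1$ with the following property. Let $x$ lie on the wall of an edge at $y$. Then there is a convex open set $\mathcal O\subset\mathbb H$, containing $\mathbb H\cap g_yB(g_y^{-1}x,\eta)$, such that the component of $x$ in $\operatorname{dev}^{-1}(\mathcal O)$ meets at most $2p$ pieces, contains no centre, and is mapped isometrically onto a convex relatively closed subset of $\mathcal O$.*

*Proof.* We may assume that $g_y$ is the identity and that the edge has colour $c\in\mathcal A$; the other case is the same. A *ridge* is the intersection of $\partial D_c$ with some $\partial D_{c'}$, $c'\ne c$, or with $a_{\alpha(y)}$. In the latter case write $c'=a$. Put $\eta_1=2^{-2p-1}\eta_0$. Recall that a Euclidean ball centred in $\overline{\mathbb H}$ meets $\mathbb H$ in a hyperbolically convex set.

Suppose that $x$ is within $\eta_1$ of a point $x'\in\overline{\mathbb H}$ on a ridge. Take $\mathcal O=\mathbb H\cap B(x',2\eta_1)$, and let $Q$ be the $\{c,c'\}$-component of $y$. For $z\in Q$, the map $g_z$ is a product of at most $2p$ reflections in the two mirrors defining the ridge. Each of these fixes $x'$, and at most doubles the distance from $x'$ on $B(x',1/2)$. Hence $g_z^{-1}\mathcal O\subset B(x',\eta_0)\subset D^+$.

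By (3.2) and Lemma 3.1(2), the piece of the strand through $z$ meets $\mathcal O$ in a wedge containing none of its centres. There are two possibilities.

- If $c'$ is ordinary, the wedge is bounded by $g_z\partial D_c$ and $g_z\partial D_{c'}$. Its angle is $\pi/p$ if $c,c'$ are linked, and $\pi/4$ otherwise.
- If $c'=a$, let $zz'$ be the $a$-edge at $z$, which exists by Proposition 2.1(1). The wedge is shared by $z$ and $z'$, is bounded by $g_z\partial D_c$ and $g_{z'}\partial D_c$, and has angle $2\pi/p$.

These wedges follow one another around the ridge, and are glued according to the ordinary edges of $Q$. By Proposition 2.1(2), either they close up with total angle $2\pi$, or they form a wedge of angle at most $\pi$. This proves the lemma in this case.

Otherwise, $x$ is at distance at least $\eta_1$ from every ridge. The spheres meet at angles bounded below. So $x$ is at an absolute positive distance from all other balls defining its piece, and the same holds as seen from the other endpoint of the edge. A ball of sufficiently small absolute radius about $x$ is then filled, within $\mathbb H$, by the two pieces adjoining the wall, and contains none of their centres. ∎

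**Proposition 3.3.** *Under (3.2), the map $\operatorname{dev}$ is an isometry onto a closed convex subset of $\mathbb H$, and $\rho_\theta$ is discrete and faithful. Moreover, there is an absolute $R$ such that any point on the wall of an edge at $y$ which lies in the closed convex hull of all centres is within hyperbolic distance $R$ of $x_y$.*

*Proof.* In Lemma 3.2, the point $g_y^{-1}x$ has height at most $1$. So $\mathcal O$ contains the hyperbolic ball of radius $\eta/2$ about $x$. Away from the walls, $\mathcal M$ is locally a subset of one convex piece. It follows that $\operatorname{dev}$ is a locally isometric embedding, and that all closed balls of radius $\eta/8$ in $\mathcal M$ are compact. Thus $\mathcal M$ is complete and geodesic, and (T1) gives the first claim.

The pieces therefore have disjoint non-empty interiors in $\mathbb H$. Since $H$ permutes them freely, $\rho_\theta$ is discrete and faithful.

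For the last claim, assume that $g_y$ is the identity, and let $x=(\xi,h)$ lie on the wall. The set $\mathcal O\cap\operatorname{dev}(\mathcal M)$ is convex, hence connected, so $\mathcal O$ contains no centre at all. If $h<\eta/4$, then the hyperbolic half-space $\mathbb H\cap B((\xi,0),\eta/2)$ contains $x$ and lies in $\mathcal O$. So $x$ is not in the closed convex hull of the centres. If $h\geq\eta/4$, then $d_{\mathbb H}(x,o)$ is bounded by an absolute constant, since $|x|\leq3$. ∎

### 3.3. Choosing the programme and the parameter

Along $Z_0$, the maps $G_j=g_{y_{2j}}=g_{y_0}T_{\nu_0}\cdots T_{\nu_{j-1}}$ are similarities. Write $x_{y_{2j}}=(\xi_j,h_j)$, so that $\xi_j=G_j(0)$ and $h_j$ is the ratio of $G_j$. By construction and Lemma 3.1(1),
$$2^{-1/\kappa}h_j\leq h_{j+1}\leq h_j,\qquad|\xi_{j+1}-\xi_j|\leq7h_j.\tag{3.3}$$

**Lemma 3.4.** *There is a programme, depending only on $m$, with the following property. For every continuum $K\subset[0,1]^{m-1}$, there are a parameter $\theta$ and a similarity $g_{y_0}$ preserving $\mathbb R^m$ such that:*

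1. *the accumulation set of $(\xi_j)$ is $K$;*
2. *$h_0\leq1/400$, and $h_j\leq j^{-1/2}$ for $j\geq1$;*
3. *each pair $i<j$ satisfies*
$$\text{(a)}\ \ |\xi_j-\xi_i|\geq h_i+\dots+h_{j-1}\qquad\text{or}\qquad\text{(b)}\ \ |\xi_j-\xi_i|^2\geq h_i;$$
4. *the set $F=\{\xi_j:j\geq0\}$ satisfies $N_r(F)\lesssim\sup_{r\leq r'\leq1}(r'/r)^2N_{r'}(K)$.*

*Moreover, (3.2) holds.*

*Proof.* **A polygonal path.** Consider a walk in $\mathbb R^{m-1}$ which starts at $0$ and proceeds in stages $t=0,1,\dots$. Stage $t$ has $2^{(t+1)m}$ rounds. In each round, the walk takes two steps of length $2^{-t-1}$ parallel to each of $e_1,\dots,e_{m-1}$ in turn. Only the signs of the steps will depend on $K$. In one round, we can change each coordinate by any of $0,\pm2^{-t}$.

Let $K_t$ be the set of corners of those closed dyadic cubes of side $2^{-t}$ in $[0,1]^{m-1}$ which meet $K$. Since $K$ is connected, $K_t$ is connected by rounds of stage $t$. From any point of $K_{t-1}$ we can reach $K_t$ in one round, by moving to the centre of the corresponding cube. As $2\#K_t\leq2^{(t+1)m}$, we can choose the signs so that stage $t$ visits all of $K_t$ and stays within $O(2^{-t})$ of $K$.

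Lift the $n$-th step of the walk ($n\geq1$) to the hyperplane $x_m=2^{-n}$ in $\mathbb R^m$, and join consecutive steps by segments parallel to $e_m$. This gives a path of segments $S_1,S_2,\dots$ which accumulates exactly on $K$. Consecutive segments are perpendicular. The length $\ell_l$ of $S_l$ is a power of $2$, and
$$2^{-l}\leq\ell_l\leq1,\qquad\operatorname{dist}(S_l,S_{l'})\geq2^{-l-1}\quad(l'\geq l+2).\tag{3.4}$$

For a unit vector $v\perp e_1$, let $Q(v)$ be the quarter turn in the plane of $e_1,v$ which takes $e_1$ to $v$. Choose a diagonal matrix $\bar O_1$ with entries $\pm1$, and then indices $i_l\in\{2,\dots,m\}$ and signs $\sigma_l$, so that with
$$\bar O_{l+1}=\bar O_lQ(\sigma_le_{i_l})$$
the vector $\bar O_le_1$ is the direction of $S_l$ for every $l$. The $\bar O_l$ are signed permutation matrices, and their underlying permutations do not depend on the signs. So the sequences $(\ell_l)$ and $(i_l)$ are computable and independent of $K$.

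**The programme.** Let $\varepsilon_l=2^{-3^{l+l_0}}$, where $l_0$ is large depending on $m$. Implicit constants in the estimates up to (3.5) do not depend on $l_0$. The programme consists of blocks $l=1,2,\dots$, and block $l$ consists of:

- $m$ terms of type $0$;
- $\kappa\log_2(\varepsilon_{l-1}/\varepsilon_l)$ equal terms of type $1$;
- $\ell_l/\varepsilon_l$ terms of type $0$;
- $\kappa$ terms of type $i_l$, all equal to one number $\mu_l$, which we call the *$l$-th turn*.

We use increments in $\{0,1,2\}$. Any required odd residue modulo $M$ can be reached through $m$ even terms. In the third part, we use the increment $2$ at all but $O(1)$ terms. Making these choices by a fixed rule gives a programme with $\ell_l/\varepsilon_l\leq\mu_l\leq3\ell_l/\varepsilon_l$. In particular, $\mu_l/\mu_{l+1}\leq\varepsilon_l$.

**The parameter.** Let $\vartheta_l=0$ if $\sigma_l=1$, and $\vartheta_l=1/2$ otherwise. The set of $\theta$ with $\operatorname{dist}(\mu_l\theta-\vartheta_l,\mathbb Z)\leq\varepsilon_l$ is a $1/\mu_l$-periodic union of closed intervals. Their length is $2\varepsilon_l/\mu_l\geq2/\mu_{l+1}$, so each contains an interval of the next set. Choose $\theta$ in all these sets. Then
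$$|U^{\mu_l}e_{i_l}-\sigma_le_{i_l}|\leq2\pi\varepsilon_l.$$

Take $h_0=\varepsilon_0/(4L)$. In the first three parts of block $l$, the orthogonal part of $G_j$ has a constant value $O_l$, and $O_{l+1}=O_lQ(U^{\mu_l}e_{i_l})$. Hence consecutive terms of the sequence $O_l\bar O_l^{-1}$ differ by $O(\varepsilon_l)$. Choose the orthogonal part of $g_{y_0}$ so that this sequence tends to the identity. Then $\|O_l-\bar O_l\|\lesssim\varepsilon_l$.

In the third part of block $l$, the point $\xi_j$ moves along a line through the vector $\ell_lO_le_1$. In the other parts it travels a total distance $O(\varepsilon_{l-1})$. The errors relative to the polygonal path are thus summable, with tails $O(\varepsilon_{l-1})$. Choose the translation part of $g_{y_0}$ so that the accumulated error tends to zero.

Say that $j$ *belongs to* $S_l$ if it lies between the start of the $(l-1)$-th turn and the end of the $l$-th turn, inclusive; for $l=1$ we start at $j=0$. For such $j$,
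$$\operatorname{dist}(\xi_j,S_l)\lesssim\varepsilon_{l-1},\qquad h_j\leq\varepsilon_{l-1}.\tag{3.5}$$
Conversely, every point of $S_l$ is within $O(\varepsilon_{l-1})$ of such a $\xi_j$. This proves (1).

**The remaining properties.** The sum of the $h_j$ over one block is at most $1$. So if $j$ belongs to $S_l$, then $jh_j\leq l\leq1/\varepsilon_{l-1}\leq1/h_j$. This gives (2).

For (3), let $S_l$ be the first segment to which $i$ belongs, and $S_{l'}$ the last to which $j$ belongs. If $l'\geq l+2$, then (3.4) and (3.5) give $|\xi_j-\xi_i|\geq2^{-l-2}\geq\sqrt{h_i}$, which is (b). Otherwise, only the $l$-th turn can occur between $i$ and $j$. For $i\leq n<j$, the orthogonal part of $G_n$ then takes $e_1$ to a vector within angle $\pi/4$ of the bisector of $O_le_1$ and $O_{l+1}e_1$. By Lemma 3.1(1), the component of $\xi_{n+1}-\xi_n$ along this bisector is at least $(4L/\sqrt2-1)h_n\geq h_n$. This gives (a).

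For (4), the points belonging to segments with $2^{-l/2}>r$ lie on a path of length $O(1+\log(1/r))$. They are covered by $O(r^{-2})$ balls of radius $r$. All other points are within $O(r)$ of the original walk in $\mathbb R^{m-1}$. Stage $t$ of that walk uses $O(N_{2^{-t}}(K))$ distinct lattice edges, and the stages with $2^{-t}<r$ are within $O(r)$ of $K$. Hence
$$N_r(F)\lesssim r^{-2}+\sum_{t\geq0:\,2^{-t}\geq r}\frac{2^{-t}}{r}N_{2^{-t}}(K),$$
and (4) follows by summing a geometric series.

Finally, (3.2) holds for vertices at most $100$ apart by Lemma 3.1(3). If $j-i\geq40$, then (2), (3) and (3.3) give $|\xi_j-\xi_i|\geq20h_i$. The balls $B(\xi_i,10h_i)$ and $B(\xi_j,10h_j)$ are then disjoint, and Lemma 3.1(1) gives the remaining cases of (3.2). ∎

## 4. Covering numbers of the limit set

Fix a continuum $K\subset[0,1]^k\subset[0,1]^{m-1}$ and make the choices in Lemma 3.4. By Proposition 3.3, we may identify $\mathcal M$ with a convex subset of $\mathbb H$. Write $x_0=x_{y_0}$, and recall that
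$$2\cosh d_{\mathbb H}\bigl((\xi,h),(\xi',h')\bigr)=\frac{|\xi-\xi'|^2+h^2+h'^2}{hh'}.\tag{4.1}$$

### 4.1. Counting centres

We first decompose a geodesic according to the pieces which it crosses.

**Lemma 4.1.** *There is an absolute $C_1$ with the following property. If $d_{\mathbb H}(x_0,x_z)\leq t$, then for some $n\leq C_1(t+1)$ there are vertices $y_0=z_0,z_0',\dots,z_n,z_n'=z$, and points $x_0=v_0,v_1,\dots,v_{n+1}=x_z$ in this order on $[x_0,x_z]$, such that:*

- *$z_i$ and $z_i'$ lie in the same strand, and $z_{i-1}'z_i$ is an ordinary edge;*
- *$v_i$ is within $R$ of $x_{z_i}$, and $v_{i+1}$ is within $R$ of $x_{z_i'}$.*

*Proof.* The segment lies in $\mathcal M$. By Lemma 3.2, any subsegment shorter than $\eta/2$ meets at most $2p$ pieces. So the segment meets at most $C_1(t+1)$ pieces, each in a closed interval.

Two pieces containing a common point are connected through a sequence of walls containing that point. We can therefore pass along the segment from the piece of $y_0$ to the piece of $z$, changing piece only across a wall. After deleting repetitions, we use each piece at most once. Let $v_i$ be the point of the $i$-th change, and $z_{i-1}'z_i$ the edge of the corresponding wall. Proposition 3.3 gives the distance bounds. ∎

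**Lemma 4.2.** *There is an absolute $s_0$ such that $\#\{z:d_{\mathbb H}(x_0,x_z)\leq t\}\leq e^{s_0(t+1)}$ for all $t\geq0$.*

*Proof.* Let $i<j$. In case (a) of Lemma 3.4(3), we have $|\xi_j-\xi_i|^2\geq(j-i)h_ih_j$. In case (b), Lemma 3.4(2) gives $|\xi_j-\xi_i|^2\geq j^{1/2}h_ih_j$. So by (4.1),
$$\exp\bigl(-d_{\mathbb H}(x_{y_{2i}},x_{y_{2j}})\bigr)\leq2(j-i)^{-1/2}.$$
By Lemma 3.1(1) and Proposition 2.1(4), there is therefore an absolute $C_2$ such that, for every strand $Z$ and every $z\in Z$,
$$\sum_{z'\in Z}\exp\bigl(-3d_{\mathbb H}(x_z,x_{z'})\bigr)\leq C_2.$$

Consider all sequences $y_0=z_0,z_0',\dots,z_n,z_n'$ satisfying the first condition of Lemma 4.1. Give each the weight $\prod_i\exp(-3d_{\mathbb H}(x_{z_i},x_{z_i'}))$. A vertex has at most $\#\mathcal C$ ordinary edges, so for fixed $n$ the total weight is at most $(C_2\#\mathcal C)^{n+1}$.

Each vertex being counted ends such a sequence with $n\leq C_1(t+1)$ and
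$$\sum_id_{\mathbb H}(x_{z_i},x_{z_i'})\leq t+2R(n+1)\leq C_3(t+1),$$
where $C_3$ is absolute. The number of these vertices is thus at most
$$e^{3C_3(t+1)}\sum_{n\leq C_1(t+1)}(C_2\#\mathcal C)^{n+1},$$
which has the required form. ∎

We now fix the constant of the introduction: let $s$ be an integer with $s\geq\max\{s_0+1,\#\mathcal C+2\}$.

### 4.2. Geodesics within one piece

For $t\geq0$, put
$$\Phi(t)=\sup_{0\leq v\leq t}e^{s(t-v)}N_{e^{-v}}(K).$$
Then
$$e^{st}\leq\Phi(t),\qquad\Phi(t+1)\lesssim\Phi(t),\qquad\Phi(u)\leq e^{-s(t-u)}\Phi(t)\quad(0\leq u\leq t).\tag{4.2}$$
For a vertex $z$, let $\mathcal S(z,u)$ be the set of points within hyperbolic distance $u$ of $x_z$ which lie on a segment $[x_z,x_{z'}]$ with $z'$ in the strand of $z$.

**Lemma 4.3.** *The set $\mathcal S(z,u)$ can be covered by $O(\Phi(u))$ hyperbolic unit balls, uniformly in $z$ and $u\geq0$.*

*Proof.* This is clear for finite strands. All rays are Möbius images of $Z_0$. By Lemma 3.1(1) and convexity of the distance function, it suffices to treat segments from a fixed $(\xi_i,h_i)$ to the points $(\xi_j,h_j)$.

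These segments have bounded height. Each lies within distance $1$ of the union of the vertical rays above its endpoints. The ray above $(\xi_i,h_i)$ contributes $O(u+1)$ balls. By (4.1), it remains to cover the points $(\xi_j,h)$ with $h\lesssim1$ and
$$|\xi_j-\xi_i|^2+h_i^2+h^2\lesssim e^uh_ih.\tag{4.3}$$

Suppose the pair $\{i,j\}$ satisfies (b) of Lemma 3.4(3). Then $|\xi_j-\xi_i|^2\geq h_i$, whichever index is larger, so $h\gtrsim e^{-u}$. By Lemma 3.4(4) and (4.2), the number of balls needed for these points is
$$\lesssim\sum_{0\leq n\leq u}N_{e^{-n}}(F)\lesssim\sum_{0\leq n\leq u}\Phi(n)\lesssim\Phi(u).$$

Now suppose the pair satisfies (a). By (4.3), $e^{-u}\lesssim h/h_i\lesssim e^u$ and $|\xi_j-\xi_i|\lesssim e^uh$. By (a) and (3.3), $\xi_j$ lies within arclength $O(e^uh)$ of $\xi_i$ on the polygonal path $\xi_0\xi_1\cdots$. So each of the $O(u+1)$ dyadic ranges of $h$ needs $O(e^u)$ balls. Since $(u+1)e^u\lesssim\Phi(u)$, the lemma follows. ∎

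### 4.3. Proof of the main result

*Proof of Theorem C.* We have $m+\#\mathcal C\leq k+s$. Extending a group to a higher dimension changes neither $\Lambda$ nor $\delta$, so we may take $d=m+\#\mathcal C$. The programme, and hence $H$ and the family $\rho_\theta$, depend only on $k$. With the choices made above, $\rho_\theta$ is discrete and faithful by Lemma 3.4 and Proposition 3.3.

**Part (1).** For $\gamma\neq1$, the point $\rho_\theta(\gamma)x_0$ lies outside $P_{Z_0}$, and so lies in a ball $g_yD_c$ with $y\in Z_0$. These balls shrink and accumulate exactly on $K$. Hence
$$\Lambda\subset K\cup\bigcup_{y\in Z_0}\bigcup_{c\in\mathcal C}g_y\overline{D_c},$$
and this set is bounded. Since $\zeta'>1$, the balls $\overline{D_c}$ miss $\mathbb R^m\cup\{\infty\}$, which is preserved by $g_y$ for $y\in Z_0$. Thus $\Lambda\cap\mathbb R^m\subset K$.

Conversely, by Proposition 2.1(5) and (3.1), for each $j\geq1$ there is $\gamma_j\neq1$ with
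$$\rho_\theta(\gamma_j)=G_jW_jU^{\chi(\gamma_j)}G_j^{-1},$$
where $W_j$ ranges over a finite set of Möbius maps. The piece $P_{Z_0}$ contains a neighbourhood of $\infty$ in $\mathbb H$, so no other piece does. Hence $\rho_\theta(\gamma_j)$ does not fix $\infty$, and $W_j(\infty)\neq\infty$.

The height of $U^{\chi(\gamma_j)}G_j^{-1}x_0$ tends to infinity, so its image under $W_j$ stays bounded. Therefore $\rho_\theta(\gamma_j)x_0$ is within Euclidean distance $O(h_j)$ of $\xi_j$. By Lemma 3.4(1), $K\subset\Lambda$.

**Part (2).** The orbit of $x_0$ consists of centres, so $\delta\leq s$ by Lemma 4.2.

For $\xi\in\Lambda$, let $x_\xi(t)$ be the unit-speed geodesic ray from $x_0$ to $\xi$. It is a locally uniform limit of segments $[x_0,x_z]$, and so lies in the closed convex hull of the centres.

Suppose that this ray meets walls at arbitrarily large times. By Proposition 3.3, it passes within $R$ of infinitely many centres. The set of $\xi\in\Lambda$ whose ray passes within $R$ of a given $x_z$ has diameter $O(e^{-d_{\mathbb H}(x_0,x_z)})$. By Lemma 4.2, the $s$-th powers of these diameters are summable. So such points $\xi$ form a set of Hausdorff dimension at most $s$.

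Otherwise, from some time $t_0$ on, the ray stays in one piece $P_Z$ and avoids its walls. The piece minus its walls is relatively open in $\mathcal M$. So for any $T>t_0$, all sufficiently good approximating segments $[x_0,x_z]$ stay in this set during $[t_0,T]$. After time $T$, such a segment either meets a wall of $P_Z$ or ends at a centre of $Z$. In both cases it passes within $R$ of a centre of $Z$ after time $T$.

Letting $T\to\infty$, we see that $\xi$ is an accumulation point of the centres of $Z$. Thus $Z$ is a ray, and $\xi$ lies in the corresponding Möbius image of $K$. There are countably many strands, so $\dim_{\mathrm H}\Lambda\leq\max\{s,\dim_{\mathrm H}K\}$.

**Part (3).** Let $t\geq0$ and $\xi\in\Lambda$. The point $x_\xi(t)$ is within distance $1$ of the point $v$ at time $t$ on some segment from $x_0$ to a centre. Decompose this segment as in Lemma 4.1, and suppose $v\in[v_i,v_{i+1}]$. By convexity of the distance function, $v$ is within $R$ of $[x_{z_i},x_{z_i'}]$. Writing $d_z=d_{\mathbb H}(x_0,x_z)$, the triangle inequality shows that $x_\xi(t)$ is within $R+1$ of
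$$\bigcup_{z:\,d_z\leq t+R}\mathcal S(z,\,t-d_z+3R).$$
By Lemma 4.3, (4.2) and Lemma 4.2, the number of hyperbolic unit balls needed to cover this union is
$$\lesssim\sum_{z:\,d_z\leq t+R}\Phi(t-d_z+3R)\leq\Phi(t+3R)\sum_ze^{-sd_z}\lesssim\Phi(t).$$
Finally, $\Lambda$ is bounded, so if $x_\xi(t)$ and $x_{\xi'}(t)$ are a bounded hyperbolic distance apart then $|\xi-\xi'|\lesssim e^{-t}$. Hence $N_{e^{-t}}(\Lambda)\lesssim\Phi(t)$, as required. ∎

## 5. Examples and applications

### 5.1. Arbitrary compact sets

*Proof of Theorem B.* After applying a similarity, we may assume that $E\subset[0,1]^k$. Define the continuum
$$K=\bigl\{(tx,t,v):x\in E,\ t\in[0,1],\ v\in[0,1]^{s-1}\bigr\}\subset[0,1]^{k+s}.$$
It is the image of $E\times[0,1]^s$ under a Lipschitz map which is bi-Lipschitz where $t\geq1/2$. Therefore
$$\dim_{\mathrm H}K=\dim_{\mathrm H}E+s,\qquad N_r(K)\approx r^{-s}N_r(E).$$
In particular, for $r\leq r'\leq1$,
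$$(r'/r)^sN_{r'}(K)\approx r^{-s}N_{r'}(E)\leq r^{-s}N_r(E).$$

Apply Theorem C with $k+s$ in place of $k$. Since $K\subset\Lambda$, we obtain $\dim_{\mathrm H}\Lambda=\dim_{\mathrm H}E+s$ and $N_r(\Lambda)\approx r^{-s}N_r(E)$. Moreover, $\Lambda\cap(\mathbb R^k+e_{k+1})=E+e_{k+1}$. Conjugating by a translation completes the proof. ∎

### 5.2. Prescribing the three dimensions

We use the following construction of Banaji & Rutar [4, §4.1]. Let $g\colon\mathbb R\to[0,k]$ be continuous, with upper right Dini derivative in $[-g(x),k-g(x)]$ at every $x$. Then there is a countable set $E_g\subset(0,1)^k$, accumulating only at $0$, such that
$$\frac{\log N_r(E_g)}{\log(1/r)}-g\bigl(\log\log(1/r)\bigr)\to0\qquad\text{as }r\to0.$$

*Proof of Theorem A.* Put $k=d-2s$. Let $f$ be a right-continuous step function which takes the values $t_2-s$ and $t_3-s$ alternately, on intervals whose lengths tend to infinity. Let
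$$g(x)=\int_{-\infty}^xe^{u-x}f(u)\,du.$$
The right derivative of $g$ is $f-g$, so the construction above applies. The lower and upper limits of $g$ at $+\infty$ are $t_2-s$ and $t_3-s$.

Let $E'\subset[0,1]^k$ be a self-similar set of dimension $t_1-s$, or a point if $t_1=s$. The set $E=E_g\cup\{0\}\cup E'$ is compact, and
$$\dim_{\mathrm H}E=t_1-s,\qquad\underline{\dim}_{\mathrm B}E=t_2-s,\qquad\overline{\dim}_{\mathrm B}E=t_3-s.$$
Theorem B now gives the required group. ∎
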